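\documentclass[10pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\tf}{\mathrm{tf}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathcal{Z}}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{The Dirichlet Problem for Einstein Metrics on the Four-Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every metric of positive Yamabe type on $S^3$ is induced on
the boundary of the closed four-ball by an Einstein metric with strictly
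convex boundary.  The Einstein constant may be any sufficiently negative
number.  The Dirichlet condition is not elliptic, so, following Helliwell's
treatment of the boundary at infinity, we replace it by boundary equations
that a solution is forced to satisfy.  The outcome is an equivalent elliptic
problem, which we solve by a degree argument.  The necessary a priori
estimate comes from the stability of the sharp Sobolev inequality.
\end{abstract}


\section{Introduction}

Let $X$ be a compact manifold with boundary $M$, and let $\gamma$ be a
Riemannian metric on $M$.  The Dirichlet problem for Einstein metrics asks
for a metric $g$, smooth up to the boundary, such that
\begin{equation} \label{dirichlet}
Ric_g = \lambda g \ \text{ on } X, \qquad g^T = \gamma \ \text{ on } M,
\end{equation}
where $g^T$ is the induced metric.  The problem is posed in this form by
Anderson \cite{A2}, and it is the classical boundary value problem of
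Euclidean quantum gravity; see \cite{W}.  This paper gives a global existence
theorem when $X$ is the four-ball.

In dimension three an Einstein metric has constant curvature.  On the ball,
\eqref{dirichlet} is then the Weyl embedding problem, solved by Nirenberg
\cite{N} and Pogorelov \cite{P}.  Much less is known in higher dimensions.
Schlenker \cite{S} solved \eqref{dirichlet} for $\gamma$ close to the
boundary metric of an Einstein manifold with pinched negative curvature and
convex umbilic boundary.  There are also results in cohomogeneity one, such
as \cite{AD, Bu}.  Anderson \cite{A2} showed that the map $g \mapsto g^T$ is
never Fredholm in H\"older spaces, whereas prescribing the conformal class
and the mean curvature is elliptic.  The local theory of the latter problem
is developed further by An and Huang \cite{AnH}.  As far as I know, all
previous existence results for \eqref{dirichlet} above dimension three are
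perturbative or assume symmetry.

More is known when the boundary is at infinity.  Every conformal class of
positive Yamabe type on $S^3$ is the conformal infinity of a complete
Einstein metric on the open ball.  This is Theorem B of Anderson \cite{A3},
and it has recently been obtained by other arguments by Loren \cite{Lo} and
by Mazurowski, Wang, Yao, and Zhou \cite{MWYZ}, following work of Chang and
Ge \cite{CG2}.  Truncating such a metric solves \eqref{dirichlet} only
approximately.  The error is not easily corrected, since the metric may be
degenerate and the Dirichlet condition is not elliptic.  We will not use this
existence theorem.

Our starting point is instead the approach to boundary regularity at infinity
of Helliwell \cite{H}, which extends that of Anderson \cite{A1}.  There too
the only datum is a boundary metric, and this datum together with the
harmonic gauge fails the complementing condition.  Helliwell derives from the
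Einstein equation a further boundary equation for the second fundamental
form, and incorporates it to obtain a classical elliptic problem.  At finite
distance the corresponding equation is the Gauss equation.  We use it in
place of the trace of the Dirichlet condition, and we add a term of order
zero that allows the discarded trace to be recovered by the maximum
principle.  This gives an elliptic problem equivalent to \eqref{dirichlet},
with no loss of derivatives.

Recall that $\gamma$ has \emph{positive Yamabe type} if it is conformal to a
metric of positive scalar curvature.  All metrics are $C^{\infty}$ unless we
say otherwise.  Our main results are the following.

\begin{main} \label{thmA}
Let $\gamma$ be a metric of positive Yamabe type on $S^3$.  There is a number
$\lambda_0 < 0$ such that for every $\lambda \leq \lambda_0$, problem
\eqref{dirichlet} has a solution on the closed four-ball with strictly convex
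boundary.
\end{main}

\begin{main} \label{thmB}
There is a universal constant $\Lambda$ with the following property.  Let
$\gamma$ be a metric of positive scalar curvature on $S^3$, with injectivity
radius at least $\ell$ and $|\nabla^j Rm_{\gamma}| \leq \ell^{-j-2}$ for
$0 \leq j \leq 8$.  Then one may take $\lambda_0 = -\Lambda \ell^{-2}$ in
Theorem \ref{thmA}.
\end{main}

In particular, every metric of positive scalar curvature on $S^3$ bounds an
Einstein four-ball.  The threshold in Theorem \ref{thmB} does not involve the
diameter, the volume, or the Yamabe constant.

Some restriction on $\lambda$ is necessary in Theorem \ref{thmA}, because
strict convexity and the Gauss equation force $2\lambda < \min R_{\gamma}$.
When $R_{\gamma} > 0$ it is natural to expect a mean convex solution for
every $\lambda \leq 0$.  I am not able to prove this, so the Ricci-flat case
remains open.  No claim is made about uniqueness.

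Both theorems rest on an a priori estimate.  We say that $\gamma$ is
\emph{$\eps$-flat} if its injectivity radius is at least $1/\eps$ and
$|\nabla^j Rm_{\gamma}| \leq \eps$ for $0 \leq j \leq 8$.  We say that a
metric $g$ with $g^T = \gamma$ is \emph{$(T,\delta)$-collared} if its inward
normal exponential map $E$ is an embedding of $M \times [0,T)$ on which
\[
|\nabla^j (E^*g - g_{\gamma})| \leq \delta \quad (0 \leq j \leq 3),
\qquad g_{\gamma} = dt^2 + e^{-2t}\gamma .
\]
The norm and the connection here are those of $g_{\gamma}$.

\begin{main} \label{thmC}
There are constants $T \geq 5$ and $0 < \delta \leq 1/100$ with the following
property.  For all $T', \delta' > 0$ there is an $\eps > 0$ such that every
$(T,\delta)$-collared metric on the four-ball with $Ric_g = -3g$ and with
$\eps$-flat boundary metric is $(T',\delta')$-collared.
\end{main}

To prove Theorem \ref{thmC} we restrict an interior distance function to the
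boundary and insert it in the Sobolev inequality.  At infinity this idea is
due to Dutta and Javaheri \cite{DJ} and Li, Qing, and Shi \cite{LQS}, and it
gives the Liouville theorems of \cite{CG2, MWYZ}.  In those theorems the
Sobolev inequality becomes an equality.  At finite distance it does not, and
there is an error involving the second fundamental form.  We control this
error with the Gauss equation and the stability theorem of Bianchi and Egnell
\cite{BE}.

The paper is arranged as follows.  Section \ref{background} fixes notation
and collects facts about geodesics and interior curvature.  In Section
\ref{bvp} we set up the elliptic boundary value problem.  Section
\ref{compactness} uses the same boundary equations to prove compactness for
collared metrics.  Theorem \ref{thmC} is proved in Section \ref{improving}.
Finally, in Section \ref{existence} we bound the diameter, treat the round
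sphere, and prove Theorems \ref{thmA} and \ref{thmB}.


\section{Background} \label{background}

We first introduce our conventions, and then prove two preliminary facts
about Einstein metrics on the ball.

\subsection{Conventions and Notation}

From now on $X$ is the closed four-ball, $M = \partial X$, and $\D$ is the
group of diffeomorphisms of $X$ which are the identity on $M$.  By an
\emph{Einstein metric} we mean one with $Ric_g = -3g$.  We write
$\gamma = g^T$, $R$ or $R_{\gamma}$ for the scalar curvature of $\gamma$,
$\nu$ for the outward unit normal, $A = \nabla \nu$ for the second
fundamental form, and $H = \tr A$.  The Laplacian is $\Delta = \tr \nabla^2$,
and $\tf$ denotes the trace free part.  For an Einstein metric the Gauss and
Codazzi equations give
\begin{equation} \label{gauss}
H^2 - |A|^2 = R_{\gamma} + 6, \qquad \dv A = dH .
\end{equation}
We let $d(p) = \dist(p,M)$, and we call a point of $M$ nearest to $p$ a
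\emph{foot} of $p$.  We fix a H\"older exponent $0 < \alpha < 1$.

If $M$ is strictly convex, then shortest paths in $X$ are geodesics which
meet $M$ at most at their endpoints.  Hence the Bishop--Gromov inequality
holds for metric balls in $X$.  We will also use the theorem of DeTurck and
Kazdan \cite{DK} that a $C^2$ Einstein metric is real analytic in harmonic
coordinates.  It implies that a connected $C^2$ Einstein manifold which is
hyperbolic on an open set is hyperbolic everywhere.

\subsection{Geodesics in the Collar}

Throughout, $T \geq 5$ and $\delta \leq 1/100$, and \emph{collared} means
$(T,\delta)$-collared.  Let $g$ be collared.  In the collar we have $d = t$,
and each point has exactly one foot.  Write $E^*g = dt^2 + g_t$.  The level
sets of $t$ have second fundamental form
\[
A_t = -\tfrac{1}{2} \partial_t g_t
    = g_t - \tfrac{1}{2} \nabla_{\partial_t}(E^*g - g_{\gamma})
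    \geq \tfrac{1}{2} g_t .
\]
In particular $M$ is strictly convex, and the tensor
\[
a = A - \gamma
\]
satisfies $|a| \leq \delta$ and $|\nabla a| \leq C$ on $M$, with $C$
universal.

\begin{lemma} \label{transversal}
Let $g$ be collared and let $d(p) \geq T$.  If $c$ is a unit speed minimizing
geodesic from $p$ to any point of $M$, then
$\langle \dot{c}, \nu \rangle \geq 1/2$ at that point.
\end{lemma}

\begin{proof}
Parametrize $c$ backwards from $M$ by $\tau$.  For $\tau < T$ it lies in the
collar, where
$\ddot{t} = -A_t(\dot{c},\dot{c}) \leq -\frac{1}{2}(1 - \dot{t}^2)$.  Let
$\tanh \tau_0 = 1/2$.  If $\dot{t}(0) < 1/2$, then
$\dot{t}(\tau) \leq \tanh(\tau_0 - \tau/2)$, so $t(4\tau_0) \leq 0$.  Since
$4\tau_0 = 2 \log 3 < T$, the geodesic would return to $M$ before reaching
$p$, which is impossible.
\end{proof}

\subsection{Interior Curvature Bounds}

The topology of the ball excludes Ricci-flat bubbles.  The following argument
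is that of Chang and Ge \cite{CG1}; see also \cite{A3}.

\begin{lemma} \label{interior}
Let $g$ be an Einstein metric on $X$ with strictly convex boundary.  If
$d(p) \geq 1$ and $\mathrm{Vol}\, B(p,1) \geq v > 0$, then
$|\nabla^j Rm_g| \leq C(j,v)$ on $B(p,1/8)$ for every $j$.
\end{lemma}

\begin{proof}
By elliptic regularity it is enough to bound
$|Rm|(q)\,(\frac{1}{2} - \dist(p,q))^2$ on $B(p,1/2)$.  If there is no such
bound, we rescale at maximum points and obtain a complete, non-flat,
Ricci-flat manifold $Y$ with Euclidean volume growth, whose compact subsets
embed in $X$.

By the $L^2$ curvature bound of Cheeger and Naber \cite{CN} for noncollapsed
Einstein four-manifolds, $\int_Y |Rm|^2 < \infty$.  By \cite{BKN}, $Y$ is
then asymptotic to $\R^4/\Gamma$ for a finite group $\Gamma$ acting freely on
$S^3$, and $\Gamma \neq 1$ by the Bishop--Gromov inequality.  Thus $Y$ is the
interior of a compact domain in $S^4$ bounded by $S^3/\Gamma$.  By the
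Mayer--Vietoris sequence this domain is a rational homology ball.  Crisp and
Hillman \cite{CH} show that if $S^3/\Gamma$ embeds in $S^4$ and
$\Gamma \neq 1$, then $\Gamma$ is the quaternion group of order $8$ or the
binary icosahedral group.

Let $\eta$ be the signature eta invariant of $S^3/\Gamma$.  The Gauss--Bonnet
and signature formulas for $Y$ read
\[
\frac{1}{8\pi^2} \int_Y |W^+|^2 + |W^-|^2 = 1 - \frac{1}{|\Gamma|},
\qquad
\frac{1}{12\pi^2} \Bigl| \int_Y |W^+|^2 - |W^-|^2 \Bigr| = |\eta| ,
\]
so $|\eta| < 2/3$.  For the two groups, however, $|\eta| = 3/4$ and
$|\eta| = 361/180$, as one sees by applying the same two formulas to
Kronheimer's spaces of type $D_4$ and $E_8$ \cite{K}.
\end{proof}


\section{An Equivalent Boundary Value Problem} \label{bvp}

Here we replace \eqref{dirichlet} by an elliptic problem.  Fix an Einstein
metric $g_0$ with strictly convex boundary, and let $\gamma_0 = g_0^T$.  In
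this section $g$ and $\gamma$ are independent variables, near $g_0$ and
$\gamma_0$.  Define a vector field $V$ on $X$ and a positive function $w$ on
$M$ by
\[
V^{\eta} = g^{\mu \beta}
   \bigl(\Gamma^{\eta}_{\mu \beta}(g) - \Gamma^{\eta}_{\mu \beta}(g_0)\bigr),
\qquad
w^4 = \tfrac{1}{3} \tr_{\gamma}\, g^T .
\]
Let $\F(g,\gamma)$ be the list of the left hand sides of
\begin{align}
Ric_g + 3g - \tfrac{1}{2} \Lie_V g &= 0 && \text{on } X, \label{F1} \\
V &= 0 && \text{on } M, \label{F2} \\
\tf_{\gamma_0}(g^T - w^4 \gamma) &= 0 && \text{on } M, \label{F3} \\
H^2 - |A|^2 - 6 - w^{-4} R_{\gamma} + 8 w^{-5}(w-1) &= 0
   && \text{on } M, \label{F4}
\end{align}
where $H$ and $|A|$ are computed from $g$.  For $m \geq 4$, and $\gamma$ in a
finite dimensional family of smooth metrics, $\F$ is a smooth map from
$C^{m,\alpha}$ metrics to
$C^{m-2,\alpha} \times C^{m-1,\alpha} \times C^{m,\alpha} \times
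C^{m-1,\alpha}$.  Let $D\F$ be its differential at $(g_0,\gamma_0)$ and let
$Lk = D\F(k,0)$.  The linearization of $V$ is
$\beta(k) = \dv\, k - \frac{1}{2} d\, \tr\, k$.  We call a solution $k$ of the
linearized Einstein equation an \emph{Einstein deformation}, and we write
$\dot{A}(k)$ for the corresponding variation of $A$.

\begin{prop} \label{bvprop}
The map $\F$ has the following properties.
\begin{enumerate}
\item For $g$ near $g_0$, $\F(g,\gamma) = 0$ if and only if $g$ is Einstein,
$V = 0$ on $X$, and $g^T = \gamma$.  Likewise $D\F(k,\dot{\gamma}) = 0$ if
and only if $k$ is an Einstein deformation, $\beta(k) = 0$, and
$k^T = \dot{\gamma}$.
\item $L$ is an elliptic boundary value problem in the sense of \cite{ADN},
and its index is zero.
\item There is a finite dimensional space $\V$ of smooth symmetric tensors on
$M$ such that $D\F$ is surjective on $C^{m,\alpha} \times \V$.
\end{enumerate}
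\end{prop}

Two comments are in order.  First, \eqref{F4} is of first order in $g$,
although on solutions it is a second order equation for $w$.  This is why no
derivative is lost.  Second, convexity enters only through the positivity of
\[
N = H\gamma_0 - A .
\]
The importance of this tensor for the Dirichlet problem is known from
\cite{A4, W} and, in Lorentzian signature, from \cite{AA}.  Linear boundary
conditions with the principal part of $L$ appear in \cite{A4}.

\subsection{Recovering the Dirichlet Condition}

\begin{proof}[Proof of Part 1]
Suppose $\F(g,\gamma) = 0$.  The contracted Bianchi identity applied to
\eqref{F1} gives $\Delta V + Ric_g(V) = 0$.  Since $Ric_g < 0$ for $g$ near
$g_0$, \eqref{F2} implies $V = 0$, and so $g$ is Einstein.  By \eqref{F3},
$g^T - w^4\gamma$ is a multiple of $\gamma_0$.  Its $\gamma$-trace vanishes,
so $g^T = w^4 \gamma$.  The Gauss equation now reads
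\[
H^2 - |A|^2 - 6 = R_{w^4 \gamma}
   = w^{-5}(-8\Delta_{\gamma} w + R_{\gamma} w).
\]
Comparing with \eqref{F4}, we find $\Delta_{\gamma} w = w - 1$.  Hence
$w = 1$.  The converse follows from \eqref{gauss}.  In the linear case the
same steps give $\beta(k) = 0$, then
$k^T = \dot{\gamma} + 4\dot{w}\gamma_0$, and then $\Delta \dot{w} = \dot{w}$.
\end{proof}

\subsection{The Complementing Condition}

\begin{proof}[Proof of Part 2]
The interior operator has principal part $-\frac{1}{2}\Delta$.  Freeze
coefficients at a boundary point in orthonormal coordinates, with $x^0$
pointing inward and Roman indices tangential.  For a unit covector $\xi$ on
$M$, the decaying solutions are $k\, e^{-x^0 + \mathrm{i} \xi \cdot x}$ with
$k$ constant.  We must show that the principal parts of the boundary
equations force $k = 0$.

Equation \eqref{F3} gives $k_{ij} = \phi\, \delta_{ij}$ for some $\phi$.  Put
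$\theta = \frac{1}{2}\tr\, k = \frac{1}{2}(k_{00} + 3\phi)$.  Then \eqref{F2}
gives
\[
-k_{0j} + \mathrm{i} \phi\, \xi_j = \mathrm{i} \theta \xi_j, \qquad
-k_{00} + \mathrm{i} \xi^j k_{0j} = -\theta .
\]
Substituting the first equation into the second, we get
$2\theta = k_{00} + \phi$.  Therefore $\phi = 0$ and
$k_{0j} = -\frac{\mathrm{i}}{2} k_{00} \xi_j$.  The principal part of
\eqref{F4} is
\[
N^{ij}(\partial_i k_{0j} + \partial_j k_{0i} - \partial_0 k_{ij}),
\]
which now equals $k_{00}\, N(\xi,\xi)$.  As $N > 0$, we conclude that
$k = 0$.

This computation applies to any positive tensor in place of $N$.  Deforming
$N$ linearly to $\gamma_0$, we arrive, up to lower order terms, at the
linearized problem for prescribed conformal class and mean curvature in
Bianchi gauge.  That problem has index zero \cite[Section 3]{A2}; see also
\cite{AnH}.
\end{proof}

\subsection{Variation of the Boundary Metric}

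We use the following unique continuation theorem.  If $k$ is an Einstein
deformation with $k^T = 0$ and $\dot{A}(k) = 0$, and $\pi_1(X,M) = 0$, then
$k = \Lie_Z g_0$ for a vector field $Z$ vanishing on $M$.  See \cite{AH}, and
Proposition 2.4 and the proof of Proposition 2.5 in \cite{A2}.  If also
$\beta(k) = 0$, then $\Delta Z = 3Z$, so $Z = 0$.  Thus
\begin{equation} \label{uc}
k \in \ker L \ \text{ and } \ \dot{A}(k) = 0
\quad \Longrightarrow \quad k = 0 .
\end{equation}

\begin{proof}[Proof of Part 3]
Einstein metrics solve the Euler--Lagrange equation of
$\int_X (R_g + 6) + 2\int_M H$, and the boundary term in the first variation
of this functional is $\int_M \langle H g^T - A, k^T \rangle$.  Let $k$ be an
Einstein deformation and let $k' \in \ker L$, so that $k'^T = 0$.  Symmetry
of the second variation gives
\begin{equation} \label{green}
\int_M \bigl\langle (\tr \dot{A}(k'))\gamma_0 - \dot{A}(k'),\ k^T
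   \bigr\rangle = 0 .
\end{equation}
Let $J$ send a smooth tensor $\dot{\gamma}$ to the class of
$D\F(0,\dot{\gamma})$ in the cokernel of $L$.  If $J\dot{\gamma} = 0$, then
by Part 1 and elliptic regularity, $\dot{\gamma} = k^T$ for a smooth Einstein
deformation $k$.  By \eqref{uc}, equation \eqref{green} imposes
$\dim \ker L$ independent linear conditions on such $\dot{\gamma}$.  Hence
the rank of $J$ is at least $\dim \ker L$.  Since the index is zero, $J$ is
onto, and a suitable $\V$ exists.
\end{proof}


\section{Local and Global Compactness} \label{compactness}

The definition of a collared metric controls three derivatives.  The boundary
equations of Section \ref{bvp} control the rest, by a bootstrap in harmonic
coordinates as in \cite{H}.

\subsection{Estimates at the Boundary}

\begin{lemma} \label{boundaryest}
Let $g$ be a collared Einstein metric whose boundary metric is $1$-flat.
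About each point of $M$ there are boundary adapted harmonic coordinates, on a
half ball of uniform size, in which $g$ and $g^{-1}$ are uniformly bounded in
$C^{8,\alpha}$.  Bounds for all derivatives of $Rm_{\gamma}$ give bounds for
$g$ in every $C^m$.
\end{lemma}

\begin{proof}
Choose harmonic coordinates $y^i$ for $\gamma$ on a ball of uniform size.  In
them $\gamma$ is bounded in $C^{9,\alpha}$, and in the coordinates $(t,y)$
the metric $g$ is bounded in $C^3$.  As in \cite[Proposition 2.1]{H}, solve
the Dirichlet problem for $\Delta_g$, with boundary values $(t,y)$, on a
smooth domain of fixed small size whose boundary contains a neighborhood of
the given point in $M$.  By the rescaled Schauder estimates, the solutions
are $C^1$ close to $(t,y)$ and bounded in $C^{3,\alpha}$.  They form
coordinates in which $g$ is bounded in $C^{2,\alpha}$.

In these coordinates the Einstein equation has the form
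\begin{equation} \label{harmonic}
g^{\mu \eta} \partial_{\mu} \partial_{\eta}\, g = Q(g, \partial g),
\end{equation}
and on the boundary we have
\[
g^{\mu \beta}\Gamma^{\eta}_{\mu \beta} = 0, \qquad
g_{ij} = \gamma_{ij}, \qquad
H^2 - |A|^2 = R_{\gamma} + 6 .
\]
Differentiate all of these equations in a tangential direction, and keep only
the trace free part of the second boundary equation.  We obtain a linear
problem for $k = \partial_j g$ with the same principal part as $L$.  Since
$N \geq \gamma$, the complementing condition holds uniformly.

Suppose $g$ is bounded in $C^{m,\alpha}$, with $2 \leq m \leq 7$.  Then the
interior right hand side is bounded in $C^{m-2,\alpha}$.  The coefficients
and data are bounded in $C^{m-1,\alpha}$ for the first order boundary
equations, and in $C^{m,\alpha}$ for those of order zero.  The local Schauder
estimates of \cite{ADN} therefore bound $k$ in $C^{m,\alpha}$ on a slightly
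smaller half ball.  Solving \eqref{harmonic} for $\partial_0^2 g$, we bound
$g$ in $C^{m+1,\alpha}$.  The lemma follows by induction, which continues
indefinitely if all derivatives of $\gamma$ are controlled.
\end{proof}

\subsection{Convergence}

\begin{prop} \label{converge}
Let $g_i$ be collared Einstein metrics with $1$-flat boundary metrics
$\gamma_i$.
\begin{enumerate}
\item For any points $o_i \in M$, a subsequence of $(X,g_i,o_i)$ converges in
the pointed $C^7$ topology to a complete Einstein manifold with boundary.
\item Suppose that $\gamma_i \rightarrow \gamma$ smoothly and that the
functions $d$ are uniformly bounded.  Then there are $\varphi_i \in \D$ such
that a subsequence of $\varphi_i^* g_i$ converges smoothly to a collared
Einstein metric with boundary metric $\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
On $\{d \leq 2\}$ we have uniform charts, by Lemma \ref{boundaryest} and
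interior regularity.  The collar gives a lower bound for the volume of
$B(o_i,1)$.  By the Bishop--Gromov inequality, all unit balls within a fixed
distance of $o_i$ have volume bounded below.  Lemma \ref{interior} then gives
uniform charts about the remaining points within that distance.  The first
statement now follows from the Cheeger--Gromov theorem.

In the second case the diameters are bounded and all derivatives are
controlled.  So, along a subsequence, there are diffeomorphisms
$\psi_i : X_{\infty} \rightarrow X$ for which $\psi_i^* g_i$ converges
smoothly.  Since $\gamma_i \rightarrow \gamma$, the restrictions of $\psi_i$
to the boundary subconverge smoothly to an isometry.  Composing $\psi_i$ with
diffeomorphisms tending to the identity, we may assume that these
restrictions all equal their limit.  Now put
$\varphi_i = \psi_i \circ \psi_{i_0}^{-1}$ for a fixed $i_0$.  The
inequalities in the definition of a collar pass to the limit.  The limiting
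map $E$ is a local diffeomorphism and a $C^1$ limit of embeddings, so it is
an embedding of $M \times [0,T)$.
\end{proof}


\section{Improving the Collar} \label{improving}

The goal of this section is the a priori estimate, whose statement we recall.

\medskip
\noindent \textbf{Theorem \ref{thmC}.}
\emph{There are constants $T \geq 5$ and $0 < \delta \leq 1/100$ with the
following property.  For all $T', \delta' > 0$ there is an $\eps > 0$ such
that every $(T,\delta)$-collared metric on the four-ball with $Ric_g = -3g$
and with $\eps$-flat boundary metric is $(T',\delta')$-collared.}

\medskip
We first show that a point at depth $\log \rho$ forces the local $L^2$ norm
of $a$ to be $O(\rho^{-1/2})$ within distance $O(\rho)$ of its feet.  A
topological argument then produces such points over every part of the
boundary.  In this section, $C$ and $c$ denote positive universal constants,
independent of $T$ and $\delta$.

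\subsection{Distance Functions on the Boundary}

Let $g$ be a collared Einstein metric and let $d(p) \geq T$.  On $M$ we put
\[
f = \dist(p,\cdot), \quad u = e^{-f/2}, \quad
s = \sqrt{1 - |\nabla f|^2}, \quad z = 1/s, \quad \rho = e^{d(p)} .
\]
Gradients and integrals are taken with respect to $\gamma$.  The function $f$
is $1$-Lipschitz, and $u \leq \rho^{-1/2}$ with equality exactly at the feet
of $p$.  Where $f$ is differentiable, $s = \langle \dot{c}, \nu \rangle$ for
any minimizing geodesic from $p$.  Hence $1/2 \leq s \leq 1$ by Lemma
\ref{transversal}.  Since $z - s = z|\nabla f|^2$ and
$u^2 |\nabla f|^2 = 4|\nabla u|^2$, we have
\begin{equation} \label{zs}
(z - s)u^6 \leq 8\rho^{-2} |\nabla u|^2 .
\end{equation}

\begin{lemma} \label{inequalities}
We have
\begin{equation} \label{volume}
\int_M s\, u^6 \leq \frac{\pi^2}{4},
\end{equation}
and for every Lipschitz function $\chi \geq 0$ on $M$,
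\begin{multline} \label{energy}
\int_M \chi^2 \Bigl[ \bigl(1 - 8|a| - 25\rho^{-2}\bigr)|\nabla u|^2
   + \Bigl( \frac{R - |a||R|}{8} + \frac{|a|^2}{10} \Bigr) u^2 \Bigr] \\
\leq 3(1 + 2\rho^{-2}) \int_M \chi^2 u^6
   + 4 \int_M \chi u |\nabla u| |\nabla \chi| .
\end{multline}
\end{lemma}

\begin{proof}
Consider the map sending a unit vector at $p$ to the point where its geodesic
meets $M$.  It is smooth where it is defined, and it sends the set of
minimizing directions onto $M$.  On that set its Jacobian is at most
$\sinh^3 f / \langle \dot{c}, \nu \rangle$, by Bishop's inequality.  The area
formula gives $\int_M s \sinh^{-3} f \leq 2\pi^2$.  As
$\sinh^{-3} f \geq 8u^6$, this proves \eqref{volume}.

Next we claim that, in the sense of distributions,
\begin{equation} \label{laplace}
\dv(z \nabla f) + H + z^2 A(\nabla f, \nabla f) \leq 3z \coth f .
\end{equation}
Let $c$ be a minimizing geodesic from $p$ to $y \in M$, and let
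$0 < \tau < f(y)$.  Since $c$ is transverse to $M$, its small variations with
fixed endpoints stay in $X$.  Hence $c(\tau)$ is conjugate to no later point
of $c$.  Near $y$, let $r$ be $\tau$ plus the length of the geodesic from
$c(\tau)$ close to $c$.  Then $r$ is smooth, $|\nabla r| = 1$, and
$\Delta_g r(y) \leq 3\coth(f(y) - \tau)$.  Its restriction $\bar{f}$ to $M$
touches $f$ from above at $y$.

If we take $f(y) - \tau$ equal to a small constant, the Hessians of these
support functions are bounded independently of $y$.  So $f$ is semiconcave,
and it is twice differentiable almost everywhere.  Let $y$ be such a point.
There $\nabla r = \nabla f + s\nu$ lies in the kernel of $\nabla^2 r$, and the
restriction of $\nabla^2 r$ to $TM$ is
$\nabla^2 \bar{f} + sA \geq \nabla^2 f + sA$.  Therefore
\begin{align*}
\Delta_g r &\geq (\gamma^{ij} + z^2 f^i f^j)(\nabla_i \nabla_j f + sA_{ij}) \\
   &= s \bigl[ \dv(z\nabla f) + H + z^2 A(\nabla f, \nabla f) \bigr] .
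\end{align*}
Letting $\tau \rightarrow 0$, we get \eqref{laplace} almost everywhere.  Now
mollify $f$ in local coordinates.  The mollified functions have gradient at
most $0.9$ and Hessian bounded above.  So the corresponding expressions
$\dv(z\nabla f)$ are uniformly bounded above, and they converge almost
everywhere.  Fatou's lemma proves the claim.

We test \eqref{laplace} with $\chi^2 e^{-f} = \chi^2 u^2$, and use
$\coth f = 1 + 2u^4/(1 - u^4)$.  The result is
\begin{equation} \label{tested}
\int_M \chi^2 u^2 G \leq 6(1 + 2\rho^{-2}) \int_M \chi^2 z u^6
   + 8\int_M \chi u |\nabla u||\nabla \chi| ,
\end{equation}
where
\begin{align*}
G &= z|\nabla f|^2 + H + z^2 A(\nabla f, \nabla f) - 3z \\
  &= (1 - s) + (z-1)^2 + \tr\, a + z^2 a(\nabla f, \nabla f)
  \ \geq\ \bigl(\tfrac{1}{2} - 4|a|\bigr)|\nabla f|^2 + \tr\, a .
\end{align*}
The Gauss equation says that $(4 + \tr\, a)\tr\, a = R + |a|^2$.  Since
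$|a| \leq 1/100$, it follows that
\[
\tr\, a \geq \tfrac{1}{4}(R - |a||R|) + \tfrac{1}{5}|a|^2 .
\]
Insert these two estimates in \eqref{tested}, bound $(z-1)u^6$ by \eqref{zs},
and divide by $2$.  This gives \eqref{energy}.
\end{proof}

\subsection{The Flat Limit}

For the rest of this section, $g_i$ is a sequence of collared Einstein
metrics whose boundary metrics $\gamma_i$ are $\eps_i$-flat, with
$\eps_i \rightarrow 0$.

Suppose that $d(p_i) \geq T$ and $e^{d(p_i)} \rightarrow \rho < \infty$.  Use
normal coordinates for $\gamma_i$ centered at a foot of $p_i$, in which
$\gamma_i$ converges to the Euclidean metric.  After passing to a
subsequence, $u_i \rightarrow u$ and $a_i \rightarrow a$ locally uniformly on
$\R^3$.  The function $\log u$ is $\frac{1}{2}$-Lipschitz, and
$u \leq u(0) = \rho^{-1/2}$.  We put
\[
m = \lim_{l \rightarrow \infty} \liminf_{i \rightarrow \infty}
    \int_{B(0,l)} s_i u_i^6 .
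\]

\begin{lemma} \label{bubble}
There are universal choices of $T$, $\delta$, and $C_0$ for which every such
limit has the following properties.
\begin{enumerate}
\item $m > \pi^2/8$.
\item If $u(y) = \rho^{-1/2}$, then $|y| \leq C_0 \rho$.
\item For each $K$ there is a constant $C_K$ such that if $\rho \geq C_K$ and
$|y| \leq K\rho$, then $\int_{B(y,1)} |a|^2 \leq C_K/\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed in three steps, increasing $T$ and decreasing $\delta$ finitely
many times.  Recall that $\rho \geq e^T$.

\textit{Step 1: Passing to the limit.}  Let $0 \leq \chi \leq 1$ be equal to
$1$ on $B(0,l)$ and supported in $B(0,2l)$, with $|\nabla \chi| \leq 2/l$.
Then $\|\nabla \chi\|_3 \leq C$.  We have $\int_M u_i^6 \leq \pi^2/2$ by
\eqref{volume}, and $R_{\gamma_i} \rightarrow 0$.  So \eqref{energy} and
H\"older's inequality give $\limsup_i \int \chi^2 |\nabla u_i|^2 \leq C$.  In
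the limit, the last term of \eqref{energy} is therefore at most a constant
times the $L^6$ norm of $u$ outside $B(0,l)$.  We let $i \rightarrow \infty$,
using weak lower semicontinuity, and then let $l \rightarrow \infty$.  This
gives $\int |\nabla u|^2 \leq C$ and
\begin{equation} \label{limitenergy}
\int_{\R^3} \Bigl[ \bigl(1 - 8|a| - 25\rho^{-2}\bigr)|\nabla u|^2
   + \tfrac{1}{10}|a|^2 u^2 \Bigr]
   \leq 3(1 + 2\rho^{-2}) \int_{\R^3} u^6 .
\end{equation}
From \eqref{zs} and \eqref{volume} we also get
\begin{equation} \label{limitvolume}
\int_{\R^3} u^6 - C\rho^{-2} \leq m \leq \frac{\pi^2}{4} .
\end{equation}
The sharp Sobolev inequality states that
\[
\mathcal{Q} := \int |\nabla u|^2
   - 3\Bigl(\frac{\pi^2}{4}\Bigr)^{2/3} \Bigl(\int u^6\Bigr)^{1/3} \geq 0 .
\]
Since $u \neq 0$, this and \eqref{limitenergy} imply
$\int u^6 \geq \pi^2/4 - C(\delta + \rho^{-2})$.  Part 1 follows from
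\eqref{limitvolume}.  Moreover, \eqref{limitenergy} and \eqref{limitvolume}
give
\begin{equation} \label{deficit}
\mathcal{Q} + \frac{1}{10}\int |a|^2 u^2
   \leq 8\int |a||\nabla u|^2 + C\rho^{-2} .
\end{equation}

\textit{Step 2: Absorbing the error.}  By the theorem of Bianchi and Egnell
\cite{BE}, we can write $u = U + v$, where
\[
U = b\, \sigma^{1/2}/\omega, \qquad
\omega = (\sigma^2 + |y - y_0|^2)^{1/2}, \qquad
\int |\nabla v|^2 \leq C\mathcal{Q} ,
\]
for some $b \in \R$, $\sigma > 0$, and $y_0 \in \R^3$.  By \eqref{deficit},
$\|v\|_6^2 \leq C(\delta + \rho^{-2})$ is small.  As $u > 0$ and
$\int U^6 = b^6 \pi^2/4$, we have $1/2 \leq b \leq 2$.  We also have
$\sigma \geq \rho/100$.  Indeed, otherwise
$u \leq \frac{1}{10}\sigma^{-1/2}$, so that
$|v| \geq \frac{1}{4}\sigma^{-1/2}$ on $B(y_0,\sigma)$ and
$\|v\|_6 \geq 1/4$.

Since $|\nabla U| \leq U/\omega$, we have
$|\nabla u|^2 \leq 2|\nabla v|^2 + 4(u^2 + v^2)\omega^{-2}$.  We apply Hardy's
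inequality $\int \phi^2 \omega^{-2} \leq 4\int |\nabla \phi|^2$ to $v$ and
then to $u$, and obtain
\begin{align*}
8\int |a||\nabla u|^2
  &\leq C\delta \int |\nabla v|^2 + \frac{1}{20}\int |a|^2 u^2
        + C\int u^2 \omega^{-4} \\
  &\leq C\delta \mathcal{Q} + \frac{1}{20}\int |a|^2 u^2 + C\sigma^{-2} .
\end{align*}
For small $\delta$ the first two terms are absorbed in \eqref{deficit}.
Hence
\begin{equation} \label{small}
\|v\|_6^2 + \int |a|^2 u^2 \leq C\rho^{-2} .
\end{equation}

\textit{Step 3: Pointwise consequences.}  We have $\sigma \geq 1$, so both
$\log u$ and $\log U$ are $1$-Lipschitz.  Applying \eqref{small} on unit
balls, we find that at every point
\begin{equation} \label{compare}
u \leq C(U + \rho^{-1}), \qquad U \leq C(u + \rho^{-1}) .
\end{equation}
Let $u(y) = \rho^{-1/2}$.  For large $T$, \eqref{compare} gives
$U(y) \geq c\rho^{-1/2}$, that is,
$\sigma^2 + |y - y_0|^2 \leq C\rho\sigma$.  So $\sigma \leq C\rho$ and
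$|y - y_0| \leq C\rho$.  This applies also to $y = 0$, and Part 2 follows.

Finally, on $B(0,K\rho + 1)$ we now have $U \geq c_K \rho^{-1/2}$ for some
$c_K > 0$.  When $\rho$ is large depending on $K$, \eqref{compare} gives the
same bound for $u$, with a smaller $c_K$.  Part 3 then follows from
\eqref{small}.
\end{proof}

From now on $T$, $\delta$, and $C_0$ are fixed as in Lemma \ref{bubble}.

\subsection{Existence of Deep Points}

\begin{lemma} \label{deep}
Let $\rho \geq e^T$ and $o_i \in M$.  For all large $i$ there is a point
$p_i$ with $d(p_i) = \log \rho$ which has a foot within $\gamma_i$-distance
$8C_0\rho$ of $o_i$.
\end{lemma}

\begin{proof}
We first claim that for large $i$, any two feet of any point $p$ with
$d(p) \leq \log \rho$ are within $\gamma_i$-distance $2C_0\rho$ of each other.
Suppose not, and take a sequence of points $p_i$ with feet $y_i$ and $y_i'$
violating this.  Then $d(p_i) \geq T$, and we may assume that $d(p_i)$
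converges.  If the distance from $y_i$ to $y_i'$ stays bounded along a
subsequence, we contradict Part 2 of Lemma \ref{bubble}.  If it tends to
infinity, we apply Part 1 at both feet.  This gives
$\int_M s_i u_i^6 > \pi^2/4$ for some $i$, contradicting \eqref{volume}.

Fix $n \in S^3 \subset \R^4$.  Using normal coordinates at $o_i$, define a map
$\Psi : M \rightarrow S^3$ of degree $\pm 1$ by
\[
\Psi(y) = \exp_n \Bigl( \frac{\pi y}{8C_0\rho} \Bigr)
\ \text{ if } |y| \leq 8C_0\rho,
\qquad \Psi = -n \ \text{ elsewhere.}
\]
For large $i$ and $d(p) \leq \log \rho$, the claim shows that the images of
any two feet of $p$ make an acute angle.  So the convex set
\[
\mathcal{C}(p) = \{ \xi \in \R^4 :
   \langle \xi, \Psi(y) \rangle > 0 \text{ for every foot } y \text{ of } p \}
\]
is nonempty.  For $d(p) \geq \log \rho$, put
$\mathcal{C}(p) = \{\xi : \langle \xi, n \rangle < 0\}$.

If the lemma fails for this $i$, the two definitions agree where
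$d = \log \rho$.  A limit of feet is a foot, so for each $\xi$ the set
$\{p : \xi \in \mathcal{C}(p)\}$ is open.  A partition of unity then gives a
continuous map $\Phi : X \rightarrow \R^4 \setminus \{0\}$ with
$\Phi(p) \in \mathcal{C}(p)$.  On $M$ we have
$\langle \Phi, \Psi \rangle > 0$, so $\Psi$ is homotopic to the restriction
of $\Phi/|\Phi|$.  That restriction has degree zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose the theorem fails for some $T'$ and $\delta'$.  Then there is a
sequence $g_i$ as above, no member of which is $(T',\delta')$-collared.

Let $o_i \in M$ be arbitrary.  By Lemma \ref{deep} and Part 3 of Lemma
\ref{bubble} with $K = 8C_0$,
\[
\limsup_{i \rightarrow \infty} \int_{B(o_i,1)} |a_i|^2 \leq C/\rho
\]
for every large $\rho$.  Since the $a_i$ are uniformly Lipschitz,
$a_i(o_i) \rightarrow 0$.  As the $o_i$ were arbitrary,
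$\sup_M |a_i| \rightarrow 0$.

Now consider any pointed limit $X_{\infty}$ given by Proposition
\ref{converge}.  Each component of its boundary is a Euclidean $\R^3$ with
$A = \gamma$.  To each component attach $\R^3 \times (-\infty,0]$ with the
metric $dt^2 + e^{-2t}dy^2$, which is the complement of a horoball in
$\mathbb{H}^4$.  The tangential Einstein equations determine
$\partial_t^2 g_t$ at $t = 0$ from $\gamma$ and $A$, so the resulting
complete metric is $C^2$ and Einstein.  It is therefore hyperbolic.  The
attached pieces are simply connected, and their lifts to $\mathbb{H}^4$ are
disjoint complements of horoballs.  But any two such complements intersect.
Hence there is just one piece, the covering is trivial, and $X_{\infty}$ is a
horoball.

Choose $o_i$ so that the condition of being $(T',\delta')$-collared fails
along the normal geodesic from $o_i$.  That is, this geodesic leaves $X$
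before time $T'$, or one of the inequalities fails on it, or it passes
through a point with two preimages under $E$.  Each failure takes place
within distance $2T'$ of $o_i$ in $X$.  In the horoball, $E$ is a global
diffeomorphism and $E^*g = g_{\gamma}$.  The $C^7$ convergence of the metrics
implies $C^4$ convergence of the maps $E$ on compact sets, and so excludes
each failure for large $i$.  This contradiction proves the theorem.
\end{proof}


\section{Existence} \label{existence}

We can now prove the two existence theorems, which for convenience we state
again.

\medskip
\noindent \textbf{Theorem \ref{thmA}.}
\emph{Let $\gamma$ be a metric of positive Yamabe type on $S^3$.  There is a
number $\lambda_0 < 0$ such that for every $\lambda \leq \lambda_0$, problem
\eqref{dirichlet} has a solution on the closed four-ball with strictly convex
boundary.}

\medskip
\noindent \textbf{Theorem \ref{thmB}.}
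\emph{There is a universal constant $\Lambda$ with the following property.
Let $\gamma$ be a metric of positive scalar curvature on $S^3$, with
injectivity radius at least $\ell$ and
$|\nabla^j Rm_{\gamma}| \leq \ell^{-j-2}$ for $0 \leq j \leq 8$.  Then one
may take $\lambda_0 = -\Lambda \ell^{-2}$ in Theorem \ref{thmA}.}

\medskip
We count collared solutions modulo two, in the manner of Anderson's degree
theory at infinity \cite{A3}.  Theorem \ref{thmC} prevents solutions from
leaving the collared class.  It remains to bound their diameter and to count
them for one boundary metric.

\subsection{A Bound for the Depth}

For $0 \leq \kappa < 1$, let $\mu_{\kappa}(\gamma)$ be the lowest eigenvalue
of
\[
-8(1 - \kappa)\Delta_{\gamma} + R_{\gamma} - \kappa |R_{\gamma}| .
\]
It is continuous in $(\kappa,\gamma)$, and its sign is unchanged by scaling
$\gamma$.  Positive Yamabe type means $\mu_0 > 0$, and $R_{\gamma} > 0$
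implies $\mu_{1/2} > 0$.

Given $\kappa > 0$, let $\eps_{\kappa} \leq 1$ be the constant of Theorem
\ref{thmC} for $T' = T + 1$ and $\delta' = \min(\delta/2, \kappa/16)$.  We
call $\gamma$ \emph{admissible} if it is $\eps_{\kappa}$-flat and
$\mu_{\kappa}(\gamma) > 0$.

\begin{lemma} \label{depth}
A collared Einstein metric with admissible boundary metric satisfies
\[
e^{2d} \leq \max\bigl(e^{2T},\ 50/\kappa,\ 25/\mu_{\kappa}(\gamma)\bigr) .
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thmC}, $|a| \leq \kappa/16$.  Let $d(p) \geq T$ and
$\rho^2 = e^{2d(p)} \geq 50/\kappa$.  Then \eqref{energy} with $\chi = 1$
gives
\[
\mu_{\kappa} \int_M u^2
  \leq \int_M \bigl[ 8(1-\kappa)|\nabla u|^2 + (R - \kappa|R|)u^2 \bigr]
  \leq 25 \int_M u^6 \leq 25\rho^{-2}\int_M u^2 . \qedhere
\]
\end{proof}

\subsection{The Round Sphere}

The next lemma is essentially known.  The uniqueness is proved by the
spinorial argument of Hijazi, Montiel, and Rold\'an \cite{HMR}, and the
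infinitesimal rigidity is of the kind proved in \cite{S}.  We give proofs in
the form that we need.

\begin{lemma} \label{round}
Let $g_0$ be the metric on $X$ of a ball of radius $r_0$ in $\mathbb{H}^4$.
Every Einstein metric on $X$ with strictly convex boundary and boundary
metric $g_0^T$ lies in the $\D$-orbit of $g_0$.  Moreover, $\ker L = 0$ at
$g_0$.
\end{lemma}

\begin{proof}
\textit{Uniqueness.}  Let $g$ be such a metric and put
$b = \frac{3}{2}\coth r_0$.  By \eqref{gauss},
$\frac{2}{3}H^2 - |\tf A|^2 = 6\coth^2 r_0$.  So $H \geq 2b$, with equality
only at umbilic points.

Let $D$ be the Dirac operator of $g$, and let $D_M$ be the intrinsic Dirac
operator on the restricted spinor bundle.  The latter anticommutes with
Clifford multiplication by $\nu$.  Put
\[
\nabla^{\pm}_Y = \nabla_Y \mp \tfrac{\mathrm{i}}{2} Y, \qquad
D^{\pm} = D \pm 2\mathrm{i}, \qquad
\B^{\pm} = D_M \pm \tfrac{3\mathrm{i}}{2}\nu .
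\]
Since $R_g = -12$, the Lichnerowicz formula gives
\begin{equation} \label{reilly}
\int_X |\nabla^{\pm}\psi|^2 - |D^{\pm}\psi|^2
   = \int_M \bigl\langle (\B^{\pm} - \tfrac{1}{2}H)\psi, \psi \bigr\rangle .
\end{equation}
The operators $\B^{\pm}$ are self-adjoint, $(\B^{\pm})^2 = D_M^2 + 9/4$, and
$\nu \B^+ = -\B^- \nu$.  The lowest eigenvalue of $D_M^2$ is
$\frac{9}{4}\sinh^{-2} r_0$, and $\B^+$ has trace zero on the corresponding
eigenspace.  So there is a spinor $\psi_0 \neq 0$ with
$\B^+ \psi_0 = b\psi_0$.

Requiring $\psi|_M$ to lie in the negative spectral subspace of $\B^{\pm}$ is
an elliptic boundary condition for $D^{\pm}$ \cite{BB}, and the two problems
are adjoint.  By \eqref{reilly} both have trivial kernel.  Hence we can solve
$D^+ \psi = 0$ with $\psi|_M - \psi_0$ in the negative spectral subspace of
$\B^+$.  Then
\[
\int_X |\nabla^+ \psi|^2 \leq \int_M (b - \tfrac{1}{2}H)|\psi|^2 \leq 0 .
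\]
So $\psi$ is $\nabla^+$-parallel and has no zeros.  It follows that $H = 2b$
and $A = (\coth r_0)\gamma$.  Attaching the complement of the hyperbolic ball
to $(X,g)$, we get a complete, simply connected $C^2$ Einstein manifold which
is hyperbolic on an open set.  It is isometric to $\mathbb{H}^4$, by a map
which we may take to be the identity on the attached part.  The restriction
of this map to $X$ is the required element of $\D$.

\textit{The kernel.}  Let $k \in \ker L$.  Since $k^T = 0$ and $M$ is umbilic,
the linearization of \eqref{gauss} shows that $\dot{A}(k)$ is trace free and
divergence free.  Write $g_0 = dr^2 + \sinh^2 r\, \bar{\gamma}$.  Integrating
along rays, we find a vector field $Z$ on $\{r > 0\}$, vanishing on $M$, for
which $k - \Lie_Z g_0 = \sinh^2 r\, h(r)$ has no $dr$ components.  Then
$h(r_0) = 0$ and $\dot{A}(k) = \frac{1}{2}\sinh^2 r_0\, h'(r_0)$.

Let $\zeta$ be a trace free, divergence free tensor on $(S^3,\bar{\gamma})$
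with $-\Delta \zeta = \theta \zeta$, and put
$\phi(r) = \int \langle h(r), \zeta \rangle$.  Pairing the tangential
linearized Einstein equations with $\zeta$ gives
\[
\phi'' + 3\coth r\, \phi' = (\theta + 2)\sinh^{-2} r\ \phi .
\]
On each sphere, $\Lie_Z g_0$ restricts to a Lie derivative of $\bar{\gamma}$
plus a multiple of $\bar{\gamma}$, so it is orthogonal to $\zeta$.  Thus
$\phi$ can be computed from $k$, and it is bounded as $r \rightarrow 0$.  The
indicial roots at $r = 0$ have opposite signs, so $\phi \rightarrow 0$ there.
As $\phi(r_0) = 0$, the maximum principle gives $\phi = 0$.  Hence
$\dot{A}(k)$ is orthogonal to every such $\zeta$, and so it vanishes.  By
\eqref{uc}, $k = 0$.
\end{proof}

\subsection{The Degree Argument}

The hyperbolic ball is collared when $r_0$ is large, because
$e^t \sinh(r_0 - t)/\sinh r_0$ tends to $1$ smoothly on $[0,T]$.  In that
case we call its boundary metric a \emph{large round metric}.

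\begin{prop} \label{path}
Let $0 < \kappa < 1$, and let $\gamma_{\tau}$, $0 \leq \tau \leq 1$, be a
smooth path of $(\eps_{\kappa}/2)$-flat metrics with
$\mu_{\kappa}(\gamma_{\tau}) > 0$.  If $\gamma_0$ is a large round metric,
then $\gamma_1$ is the boundary metric of a collared Einstein metric.
\end{prop}

\begin{proof}
By Lemma \ref{depth} and Proposition \ref{converge}, the collared Einstein
metrics with boundary metric on the path form a compact set modulo $\D$.  For
fixed $\V$, the surjectivity in Part 3 of Proposition \ref{bvprop} is an open,
$\D$-invariant condition on the background metric.  So a single finite
dimensional space $\V$ serves for all of these metrics.

Extend the path slightly beyond $[0,1]$, and for
$q = (\tau,\zeta) \in \R \times \V$ put $\gamma_q = \gamma_{\tau} + \zeta$.
Let $P$ be a connected open neighborhood of $[0,1] \times \{0\}$ on which
$\gamma_q$ is admissible.  Define
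\[
\Z = \{ (q,g) : q \in P,\ g \text{ collared and Einstein},\
   g^T = \gamma_q \}/\D ,
\]
with the quotient of the $C^{\infty}$ topology.  Isometries between
convergent sequences of metrics subconverge, so $\Z$ is Hausdorff.  The
projection $\Pi : \Z \rightarrow P$ is proper, again by Lemma \ref{depth} and
Proposition \ref{converge}.  After shrinking $P$, we may therefore assume that
$\V$ serves at every point of $\Z$.

We claim that $\Z$ is a manifold without boundary, of the same dimension as
$P$.  Fix a point $(q_0,g_0)$, and use $g_0$ as the background metric in
Section \ref{bvp}.  By Proposition \ref{bvprop} and the implicit function
theorem, the nearby solutions $(q,g)$ of $\F(g,\gamma_q) = 0$ form a manifold
$\mathcal{S}$ of dimension $\dim P$.  By elliptic regularity, $\mathcal{S}$ is
a smooth family of smooth metrics.  These metrics are Einstein and have
boundary metric $\gamma_q$.  By Theorem \ref{thmC}, $g_0$ is
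$(T+1,\delta/2)$-collared, so they are collared if $\mathcal{S}$ is small
enough.  This gives a map $\mathcal{S} \rightarrow \Z$.

The condition $V = 0$ says that the identity map from $(X,g)$ to $(X,g_0)$ is
harmonic.  The operator $\Delta - 3$ is invertible on vector fields vanishing
on $M$.  So each metric near $g_0$ is carried to one with $V = 0$ by a unique
element of $\D$ near the identity, and this element varies smoothly in smooth
families.  Also, if $\varphi_i \in \D$ and both $g_i$ and $\varphi_i^* g_i$
tend to $g_0$, then $\varphi_i$ tends to the identity, because an isometry
fixing $M$ is trivial.  It follows that $\mathcal{S} \rightarrow \Z$ is a
chart near $(q_0,g_0)$, and that these charts are smoothly compatible.  This
proves the claim.

The smooth proper map $\Pi$ now has a degree modulo two.  By Lemma
\ref{round}, the point $(0,0)$ has exactly one preimage.  The kernel of the
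differential of $\Pi$ there is $\ker L = 0$, so $(0,0)$ is a regular value.
The degree is therefore one, and $\Pi$ is onto.  In particular $(1,0)$ is in
its image.
\end{proof}

To produce paths, we use the theorem of Marques \cite{M} that the space of
metrics of positive scalar curvature on $S^3$ is path connected.  We also note
that if $g$ is Einstein with boundary metric $l^2\gamma$, then $l^{-2}g$
solves \eqref{dirichlet} with $\lambda = -3l^2$.

\begin{proof}[Proof of Theorem \ref{thmA}]
Join a round metric to a metric of positive scalar curvature conformal to
$\gamma$ by Marques' theorem, and continue to $\gamma$ within the conformal
class.  After smoothing, we have a smooth path $\gamma_{\tau}$ with
$\mu_0(\gamma_{\tau}) > 0$.  By compactness there is a $\kappa > 0$ with
$\mu_{\kappa}(\gamma_{\tau}) > 0$ for all $\tau$.  For every sufficiently
large $l$, the path $l^2 \gamma_{\tau}$ satisfies the hypotheses of
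Proposition \ref{path}.  Collared metrics have strictly convex boundary, so
the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $\kappa = 1/2$ and $\Lambda = 12\, \eps_{\kappa}^{-2}$.  If
$\lambda = -3l^2 \leq -\Lambda \ell^{-2}$, then
$l\ell \geq 2/\eps_{\kappa}$.  So $l^2\gamma$ is $(\eps_{\kappa}/2)$-flat, as
is every larger multiple of $\gamma$.  Join a round metric to $\gamma$ by a
smooth path of metrics of positive scalar curvature.  Multiply this path by a
constant $l_1^2 \geq l^2$ so large that it starts at a large round metric and
consists of $(\eps_{\kappa}/2)$-flat metrics.  Then continue from
$l_1^2\gamma$ to $l^2\gamma$ by scaling, and reparametrize to make the whole
path smooth.  The scalar curvature is positive throughout, so
$\mu_{1/2} > 0$.  Proposition \ref{path} applies and completes the proof.
\end{proof}


\end{document}
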